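\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathscr L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\at}{\mathrm{at}}
\newcommand{\one}{\mathbf 1}

\title[Magnetic tunneling between two nuclei]{Tunneling for the hydrogen molecular ion\\ in a constant magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an electron attracted by two nuclei in $\R^3$, in a constant magnetic field of any strength and direction. We show that the two lowest eigenvalues never cross. We then compute the leading term of their difference when the nuclei move apart, for every orientation of the molecule. The result is the magnetic counterpart of the Holstein--Herring formula.
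\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The hydrogen molecular ion is the basic example of a double well. Without magnetic field, its two lowest levels differ by a quantity of order $Re^{-R}$ in atomic units, where $R$ is the distance between the nuclei. The constant in front was found by Holstein and Herring \cite{Hol52,Her62}. Superposing two atomic orbitals gives a wrong value, because each nucleus deforms the tail of the other orbital. Rigorous treatments can be found in \cite{Har80,GGHS85}.

The same question arises with a magnetic field, for molecules in strong fields \cite{TL06} and in the theory of hopping conduction \cite{SE84}. When the field is parallel to the molecule, rotation invariance reduces the problem to real Schr\"odinger operators, as for the atom \cite{AHS81}. For the other orientations, we know of no proof of an asymptotic formula for the gap, or even of its positivity.

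Positivity is a real issue here. Fefferman, Shapiro and Weinstein constructed magnetic double wells with a degenerate groundstate \cite{FSW25}, see also \cite{BFGHSW26}. Beyond the weak fields of \cite{HS87}, the lower bounds available for electric wells concern compactly supported wells in the plane. Radial wells are treated in \cite{FSW22,HK24,Mor24}, in the semiclassical limit. The limit $R\to\infty$ is the subject of \cite{FKSW26}, where a Gaussian lower bound is proved for small fields, up to a factor $e^{-CR^{1+\delta}}$ and outside a set of distances of density zero. The extension to three dimensions and to other orientations of the field is raised as a question in \cite{FSW25}. The Coulomb potential adds a second difficulty. It leaves no free region between the wells, and Gaussian decay of magnetic eigenfunctions can be destroyed by perturbations that break rotation invariance \cite{Erd96}.

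Our starting point is the work of Fournais, Morin and Raymond \cite{FMR23} on radial wells of the magnetic field. Building on \cite{FSW22}, they write the one-well groundstate, outside the well, as a superposition of Gaussians with a \emph{positive} weight. A complex translation then removes the oscillations of the interaction integral. Since $1/|x|$ is itself a positive superposition of Gaussians, this idea can be applied to every term of the perturbation series of the two-center operator. All these terms turn out to be positive, and this is what allows us to handle the Coulomb tails.

\subsection{The tunneling result}
We write $x=(z,y)\in\R^3$, with $z=x_1+ix_2$ and $y=x_3$. For $b>0$, let
\[\LL=(-i\nabla-\mathbf A)^2,\qquad \mathbf A=\tfrac b2(-x_2,x_1,0).\]
Fix a charge $Z>0$ and an angle $\vartheta\in[0,\frac\pi2]$. The two-center operator is
\[H=\LL-U(x)-U(x-a),\qquad U(x)=\frac Z{|x|},\qquad a=R(\sin\vartheta,0,\cos\vartheta).\]
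Its essential spectrum is $[b,\infty)$ and it has infinitely many eigenvalues below $b$, see \cite{AHS78}. We call $\lambda_1\leq\lambda_2$ the two lowest ones.

\begin{theorem}\label{thm.simple}
Let $Z_1,\dots,Z_n>0$ and let $a_1,\dots,a_n$ lie in a plane parallel to the field. Then the lowest eigenvalue of $\LL-\sum_jZ_j|x-a_j|^{-1}$ is simple. In particular, $\lambda_1<\lambda_2$ for all $b,Z,R,\vartheta$. The groundstate of $H$ is even under the symmetry \eqref{eq.P} exchanging the nuclei.
\end{theorem}

Let $E_0<b$ be the lowest eigenvalue of the atom $H_\at=\LL-U$, and let $\phi$ be its positive normalized groundstate. We set
\[\kappa=\sqrt{b-E_0},\qquad \nu=\frac Z{2\kappa},\qquad \sigma=\frac{\kappa^2}{2b},\]
and, with ${}_1F_1$ the Kummer function,
\begin{align*}
\mathfrak a&=\lim_{y\to+\infty}y^{-\nu}e^{\kappa y}\sqrt{\frac b{2\pi}}\int_{\R^2}e^{-b|z|^2/4}\phi(z,y)\dd z,\\
\mathfrak k&=\int_{\R^3}U\phi\;e^{-b|z|^2/4}\,{}_1F_1\big(\sigma;1;\tfrac b2|z|^2\big)\dd x.
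\end{align*}

\begin{theorem}\label{thm.main}
The constants $\mathfrak a$ and $\mathfrak k$ are well defined, finite and positive. As $R\to\infty$, we have $\lambda_2-\lambda_1\sim\Lambda(R)$, where, if $0\leq\vartheta<\frac\pi2$,
\[\Lambda(R)=4\kappa\,\mathfrak a^2\,e^{-\nu\cos\vartheta}\,(R\cos\vartheta)^{2\nu}\exp\Big(-\frac b4R^2\sin^2\vartheta-\kappa R\cos\vartheta\Big),\]
and, if $\vartheta=\frac\pi2$,
\[\Lambda(R)=\frac{\sqrt b\,\Gamma(\sigma)}{4\pi^{3/2}}\,\mathfrak k^2\,\Big(\frac{bR^2}2\Big)^{-\sigma}\frac{e^{-bR^2/4}}{\sqrt{\ln R}}.\]
\end{theorem}

A few comments are in order.
\begin{enumerate}
\item The field $b$ and the charge $Z$ are arbitrary, and no distance is excluded.
\item The factor $e^{-\nu\cos\vartheta}$ is the analogue of Herring's factor $1/e$.
\item The statement is not uniform as $\vartheta\to\frac\pi2$, and we do not estimate the remainder.
\item Theorem \ref{thm.simple} covers linear molecules in any orientation. Some geometric condition is to be expected, since three wells on a triangle orthogonal to the field can produce crossings \cite{HKS23}.
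\end{enumerate}

\subsection{Organization and strategy}
In Section \ref{sec.2} we prove Theorem \ref{thm.simple} and introduce a cone of Gaussian mixtures, which contains the groundstate of $H$. In Section \ref{sec.3} we collect rough spectral estimates and separate the core of each nucleus from its tail.

Section \ref{sec.4} expresses the gap through a positive interaction term. We start from an exact identity, so that there is no remainder to compare with the gap. The main point is Proposition \ref{prop.local}: near a nucleus, the eigenfunctions can be replaced by $\phi$ with a small \emph{relative} error, when tested against the cone.

In Section \ref{sec.5} we write the interaction term as an integral $\int e^{-X^2J}\dd M$, where $X=R\sin\vartheta$, the measure $M$ is positive, and $J$ is monotone in the strength of each interaction with a nucleus. We estimate it first for $\vartheta=\frac\pi2$, and then for $\vartheta<\frac\pi2$.

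\section{Gaussian mixtures and the one-center operator}\label{sec.2}
The statements are invariant under dilations, so we assume from now on that $b=4$. Then $\LL=\LL_\perp-\partial_y^2$, with
\[\LL_\perp=-\Delta_z+4|z|^2-4(z\partial_z-\bar z\partial_{\bar z}),\qquad \LL_\perp\Omega=4\Omega,\qquad\Omega=e^{-|z|^2}.\]
We write $a=(X,0,Y)$, $U_\ell=U$ and $U_r=U(\cdot-a)$. The self-adjoint involution
\begin{equation}\label{eq.P}
Pf(x)=e^{X(z-\bar z)}f(a-x)
\end{equation}
commutes with $\LL$ and exchanges $U_\ell$ and $U_r$. We will use the formula
\begin{equation}\label{eq.U}
U(x)=\int_0^\infty e^{-s|x|^2}\mu(\mathrm ds),\qquad \mu(\mathrm ds)=\frac{Z\dd s}{\sqrt{\pi s}},
\end{equation}
together with the Dyson series
\begin{equation}\label{eq.Dyson}
e^{-t(\LL-W)}=\sum_{n\geq0}\int_{0<t_1<\dots<t_n<t}e^{-t_1\LL}We^{-(t_2-t_1)\LL}\cdots We^{-(t-t_n)\LL}\dd t_1\cdots\mathrm dt_n.
\end{equation}
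It converges in norm whenever $|W|$ is bounded by a finite sum of Coulomb potentials, since $\|We^{-t\LL}\|\leq Ct^{-1/2}$ by the Hardy and diamagnetic inequalities.

\subsection{Proof of Theorem \ref{thm.simple}}
We use a Perron--Frobenius argument in Fourier variables, a device that goes back at least to Faris \cite{Far72}. After a rotation and a magnetic translation, the nuclei lie in $\{x_2=0\}$. The unitary map
\[\mathscr Ff(x_1,k,y)=(2\pi)^{-1/2}\int e^{-ikx_2+2ix_1x_2}f(x)\dd x_2\]
turns $\LL$ into $-\partial_1^2-\partial_y^2+(k-4x_1)^2$. For each $k$, this operator has a strictly positive heat kernel in $(x_1,y)$. Multiplication by $e^{-s|x-a_j|^2}$ becomes convolution in $k$ with a Gaussian, followed by multiplication by a positive function. By \eqref{eq.U}, each term of \eqref{eq.Dyson} preserves positivity in the variables $(x_1,k,y)$, and the term $n=1$ improves it.

The bottom of the spectrum is an eigenvalue. By \cite[Theorem XIII.44]{RS4}, it is simple and has an eigenfunction $\psi$ with $\mathscr F\psi>0$. Finally, $\mathscr FPf(x_1,k,y)=\mathscr Ff(X-x_1,4X-k,Y-y)$, so the groundstate of $H$ satisfies $P\psi=\psi$. \qed

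\subsection{Admissible Gaussians}
We say that
\[g(z)=\exp\big(-\alpha|z|^2+X(\beta z+\gamma\bar z)\big)\]
is \emph{admissible} if $0\leq\gamma\leq\alpha-1$ and $0\leq\beta-\gamma\leq2$. We then let $p=\beta/(\alpha+1)\in[0,1]$. A complex translation of the integration variable gives, for two such functions,
\begin{equation}\label{eq.pair}
\langle\tilde g,g\rangle=\int_{\R^2}\overline{\tilde g}\,g\dd z=\frac\pi{\alpha+\tilde\alpha}\exp\Big(X^2\,\frac{(\beta+\tilde\gamma)(\gamma+\tilde\beta)}{\alpha+\tilde\alpha}\Big)>0.
\end{equation}
Multiplication by $e^{-s|z|^2}$ will be called a \emph{left vertex} of strength $s$, and multiplication by $e^{-s|z-X|^2}$ a \emph{right vertex}. We let $N(g)=\int\Omega g$.

\begin{lemma}\label{lem.gauss}
The positive multiples of admissible Gaussians are preserved by $P$, by the vertices, and by the flow $e^{-t\LL_\perp}$. The flow is given by
\begin{equation}\label{eq.flow}
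\dot\alpha=-4(\alpha^2-1),\qquad\dot\beta=-4(\alpha-1)\beta,\qquad\dot\gamma=-4(\alpha+1)\gamma.
\end{equation}
It preserves $p$ and multiplies $N$ by $e^{-4t}$. A left vertex adds $s$ to $\alpha$, and a right vertex adds $s$ to $\alpha$, $\beta$ and $\gamma$. They multiply $N$ by $\frac{\alpha+1}{\alpha+1+s}e^{-X^2j}$, where $j\geq0$ is respectively
\begin{equation}\label{eq.j}
j_\ell=\frac{s\beta\gamma}{(\alpha+1)(\alpha+1+s)},\qquad j_r=\frac{s(\alpha+1-\beta)(\alpha+1-\gamma)}{(\alpha+1)(\alpha+1+s)}.
\end{equation}
\end{lemma}

\begin{proof}
Inserting $c(t)g$ in $\partial_t+\LL_\perp$ gives \eqref{eq.flow} and $\dot c/c=4X^2\beta\gamma-4\alpha$. Hence $\beta/(\alpha+1)$ and $\gamma/(\alpha-1)$ are constant. The derivative of $\beta-\gamma$ is $8\gamma-4(\alpha-1)(\beta-\gamma)$. It is nonnegative when $\beta-\gamma=0$ and nonpositive when $\beta-\gamma=2$, so the flow preserves admissibility. The map $P$ replaces $(\beta,\gamma)$ by $(\alpha+1-\beta,\alpha-1-\gamma)$. The remaining claims follow from $\LL_\perp\Omega=4\Omega$ and \eqref{eq.pair}.
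\end{proof}

A function $f(y)g(z)$, with $g$ admissible and $0\leq f\in L^1\cap L^2$, is called \emph{elementary}. For such a function, $N$ includes the integration in $y$. Let $\mathscr G$ be the closed convex cone of $L^2(\R^3)$ generated by the elementary functions. By \eqref{eq.pair}, two elements of $\mathscr G$ have a nonnegative scalar product. By \eqref{eq.U}, \eqref{eq.Dyson} and Lemma \ref{lem.gauss}, the cone $\mathscr G$ is invariant under $P$ and $e^{-tH}$.

A \emph{centered mixture} is a function $k=\int_{[1,\infty)}e^{-\alpha|z|^2}m_y(\mathrm d\alpha)$, where each $m_y$ is a positive measure. The mass of $m_y$ is $k(0,y)$. Thus \eqref{eq.pair} and its derivative in $\tilde\beta$ give, for $g$ elementary,
\begin{equation}\label{eq.centered}
0\leq\langle k,g\rangle\leq\|k\|_\infty N(g),\qquad 0\leq\langle zk,g\rangle\leq Xp(g)\|k\|_\infty N(g).
\end{equation}
Both upper bounds are equalities when $k=\Omega$.

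\subsection{The atom}
The groundstate $\phi$ is bounded and decays exponentially. Let $S_t=e^{-t(H_\at-E_0)}$. By the proof of Theorem \ref{thm.simple}, $\phi$ is a positive multiple of $\lim_{t\to\infty}S_te^{-|x|^2}$. So it is a limit of centered mixtures. It is therefore a centered mixture, by Bernstein's theorem applied to $\phi/\Omega$ as a function of $|z|^2$.

If $g$ is elementary, \eqref{eq.U} and \eqref{eq.Dyson} give a representation
\[S_tg=\int g'\,\pi_t(\mathrm dg'),\qquad\pi_t\geq0,\]
where each $g'$ is elementary and is obtained from $g$ by the flow and by left vertices. The next lemma says that the atom contracts the parameter $p$.

\begin{lemma}\label{lem.atom}
There are $C,\delta>0$ such that, for all $X>0$, $t>0$ and all elementary $g$,
\[\int N(g')\,\pi_t(\mathrm dg')\leq CN(g),\qquad\int p(g')N(g')\,\pi_t(\mathrm dg')\leq Ce^{-\delta t}N(g).\]
\end{lemma}

\begin{proof}
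For $m=0,1$, the Dyson series shows that $S_t(z^m\Omega)=z^mk_m(t)$, where $k_m(t)$ is a centered mixture. The two integrals are $\langle k_0(t),g\rangle$ and $X^{-1}\langle zk_1(t),g\rangle$. By \eqref{eq.centered}, it suffices to prove that $\|k_0(t)\|_\infty\leq C$ and $\|k_1(t)\|_\infty\leq Ce^{-\delta t}$.

We have $k_m(t)=e^{-t\mathfrak h_m}\Omega$, where $\mathfrak h_m=-\Delta+4|z|^2-4m-U-E_0$ acts on functions on $\R^{2+2m}\times\R$ that are radial in the first factor. On $L^2$, this is $H_\at-E_0$ restricted to angular momentum $m$. So $\mathfrak h_m\geq e_m$, with $e_0=0$ and $e_1>0$. Since $U$ is in the Kato class, $e^{-t\mathfrak h_m}$ is bounded on $L^\infty$ for $t\leq1$, and $e^{-\mathfrak h_m}$ maps $L^2$ to $L^\infty$ \cite{Sim82}. Hence $\|e^{-t\mathfrak h_m}r\|_\infty\leq Ce^{-e_mt}$ for $r=\Omega\one_{|y|\leq L+1}$, where we fix $L=2Z/\kappa^2$.

Let $\chi(y)\in[0,1]$ be smooth, zero for $|y|\leq L$ and one for $|y|\geq L+1$. Since $\mathfrak h_m\Omega=(\kappa^2-U)\Omega$, we have $(\mathfrak h_m-\kappa^2/2)(\chi\Omega)\geq-Cr$. As $\Omega\leq\chi\Omega+r$, Duhamel's formula gives
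\[k_m(t)\leq e^{-t\mathfrak h_m}r+e^{-\kappa^2t/2}\chi\Omega+C\int_0^te^{-\kappa^2(t-\tau)/2}e^{-\tau\mathfrak h_m}r\dd\tau.\]
Both bounds follow.
\end{proof}

\section{First estimates on the two-center operator}\label{sec.3}

\begin{proposition}\label{prop.rough}
For large $R$, the two lowest eigenvalues are $\lambda_1=E_+$ and $\lambda_2=E_-$, with
\begin{equation}\label{eq.E}
E_\pm=E_0-\frac ZR+\mathscr O(R^{-2}).
\end{equation}
They have eigenfunctions $\psi_\pm$ such that $P\psi_\pm=\pm\psi_\pm$, $\psi_+\in\mathscr G$, and $\psi_\pm-(\phi\pm P\phi)\to0$ in $L^2$ and in $L^\infty$.
\end{proposition}

\begin{proof}
By the IMS formula, $H$ has at most two eigenvalues below $E_0+c$, for some $c>0$. Moreover $(H-E_0+Z/R)\phi=(Z/R-U_r)\phi=\mathscr O(R^{-2})$ in $L^2$. The spectral theorem in each parity sector gives \eqref{eq.E} and the convergence in $L^2$. For a large constant $C$, the operator $(H+C)^{-1}$ is bounded from $L^2$ to $L^\infty$ uniformly in $R$, by the diamagnetic inequality. This gives the convergence in $L^\infty$. By Theorem \ref{thm.simple}, $E_+<E_-$. Finally, $\psi_+$ can be taken to be a positive multiple of $\lim_{t\to\infty}e^{-t(H-E_+)}e^{-|x|^2}\in\mathscr G$.
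\end{proof}

We fix $\eta=10^{-3}$ and $s_*=4\eta^{-4}$, and we split $U$ into a core and a bounded tail:
\[U^>=\int_{s_*}^\infty e^{-s|x|^2}\mu(\mathrm ds),\qquad U^<=U-U^>.\]
Let
\[H_\at^\flat=\LL-U^<,\qquad H^\flat=\LL-U_\ell^<-U_r^<,\qquad G(E)=(H^\flat-E)^{-1}.\]
Since $U^>$ is strictly positive and $E_0<4$, we have $\inf\operatorname{sp}H_\at^\flat>E_0$. By the IMS formula there are $c,R_0>0$ such that
\begin{equation}\label{eq.flat}
H^\flat\geq E_0+c\qquad\text{whenever }|a|\geq R_0.
\end{equation}
For $E$ near $E_0$, the operator $G(E)=\int_0^\infty e^{tE}e^{-tH^\flat}\dd t$ is thus uniformly bounded and preserves $\mathscr G$.

\section{The interaction term}\label{sec.4}
A \emph{source} is a nonzero centered mixture carried by $\{\alpha\geq2\}$ and bounded by $Ce^{-2|x|^2}/|x|$. The two main examples are
\[h=U^>\phi,\qquad h^\sharp=e^{|x|^2}U^>.\]
The interaction between two sources is
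\[w_E(h_1,h_2)=\langle h_1,G(E)Ph_2\rangle=w_E(h_2,h_1)\geq0.\]
The goal of this section is the following reduction.

\begin{proposition}\label{prop.w}
As $R\to\infty$,
\[(1+o(1))(\lambda_2-\lambda_1)=\sum_{E\in\{E_+,E_-\}}\Big(w_E(h,h)+o(1)\big(w_E(h,h^\sharp)+w_E(h^\sharp,h^\sharp)\big)\Big).\]
\end{proposition}

It rests on a comparison between $\psi_\pm$ and $\phi$ in the core of the left nucleus.

\begin{proposition}\label{prop.local}
There is $\varepsilon(R)\to0$ such that
\[\big|\langle g,U^>(\psi_\pm-\phi)\rangle\big|\leq\varepsilon(R)\,\langle g,h^\sharp\rangle\qquad\text{for all }g\in\mathscr G.\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop.w}}
Let $f_\pm=U^>\psi_\pm$ and $G_\pm=G(E_\pm)$. The eigenvalue equations read $\psi_\pm=G_\pm(f_\pm\pm Pf_\pm)$. Inserting them in $\langle f_-,\psi_+\rangle=\langle\psi_-,f_+\rangle$ gives
\[\langle f_-,(G_--G_+)f_+\rangle=\langle f_-,(G_++G_-)Pf_+\rangle.\]
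The left-hand side equals $(E_--E_+)\langle G_-f_-,G_+f_+\rangle$. By Proposition \ref{prop.rough}, $f_\pm\to h$ in $L^2$. Also $(H^\flat-E_\pm)\phi\to h$. Hence $G_\pm f_\pm\to\phi$, and the left-hand side is $(1+o(1))(\lambda_2-\lambda_1)$.

On the right-hand side, $G_\pm Pf_+\in\mathscr G$. By Proposition \ref{prop.local}, we may replace $f_-$ by $h$, with an error at most $\varepsilon\langle h^\sharp,G_\pm Pf_+\rangle$. For $h_1\in\{h,h^\sharp\}$ we have $\langle h_1,G_\pm Pf_+\rangle=\langle G_\pm Ph_1,f_+\rangle$ and $G_\pm Ph_1\in\mathscr G$. A second application of Proposition \ref{prop.local} replaces $f_+$ by $h$, with an error at most $\varepsilon w_{E_\pm}(h_1,h^\sharp)$. \qed

\subsection{Proof of Proposition \ref{prop.local}}
Write $\psi=\psi_\pm$, $E=E_\pm$ and $d=\psi-\phi$. If $\vartheta=0$, the elements of $\mathscr G$ are nonnegative functions, and the claim follows from $\|e^{-|x|^2}d\|_\infty\to0$. We now assume $\vartheta>0$, so that $X$ is of order $R$. By Proposition \ref{prop.rough},
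\begin{equation}\label{eq.d}
\|\psi\|_\infty+\|d\|_\infty\leq C,\qquad\sup_{|z|\leq X/2}|d|\to0.
\end{equation}

\subsubsection{A crude bound}
Let $g$ be elementary. In the variable $z$, $|g|$ is a real Gaussian centered at $X(\beta+\gamma)/2\alpha$, and
\begin{equation}\label{eq.crude}
\|g\|_{L^1}=\frac{\alpha+1}\alpha e^{X^2\tau}N(g),\qquad\tau=\frac{(\beta-\gamma)^2}{4\alpha}+\frac{\beta\gamma}{\alpha(\alpha+1)}\leq3p.
\end{equation}
We introduce
\[q(g)=\big(\beta-\eta^2(\alpha+1)\big)_+,\qquad N_*(g)=e^{X^2q(g)/2}N(g).\]
By Lemma \ref{lem.gauss}, $q$ does not increase under the flow or under left vertices. A right vertex increases it by at most $s$.

If $q\leq2\eta$, then $p\leq2\eta$ and $(\beta-\gamma)^2\leq\min(4,8\eta^2+8\eta^4\alpha^2)$. Therefore
\begin{equation}\label{eq.tau}
q\leq2\eta\quad\Longrightarrow\quad\tau\leq2\eta^2+\min(\alpha^{-1},2\eta^4\alpha)+8\eta^2\leq12\eta^2.
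\end{equation}
In particular the following quantity is finite:
\[\Theta=\sup\big\{|\langle g,d\rangle|/N_*(g):\ g\neq0\text{ elementary},\ q(g)\leq\eta\big\}.\]
We also have
\begin{equation}\label{eq.psi}
|\langle g,\psi\rangle|\leq C(1+\Theta)N_*(g)\qquad\text{whenever }q(g)\leq2\eta.
\end{equation}
For $q\leq\eta$, this follows from \eqref{eq.centered} with $k=\phi$. For $\eta<q\leq2\eta$, it follows from \eqref{eq.d}, \eqref{eq.crude} and \eqref{eq.tau}, since $12\eta^2\leq\eta/2$.

\subsubsection{The effect of the right nucleus}
We claim that
\begin{equation}\label{eq.right}
|\langle g,U_r\psi\rangle|\leq CX^{-1}(1+\Theta)N_*(g)\qquad\text{whenever }q(g)\leq\eta.
\end{equation}
For such $g$ we have $p\leq\eta$. We use \eqref{eq.U} and split the integral at $s=\eta$.

If $s\leq\eta$, then \eqref{eq.j} gives $j_r\geq(1-\eta)^2\frac{2s}{2+s}\geq\frac34s$. So $g_s=e^{-s|x-a|^2}g$ satisfies $q(g_s)\leq2\eta$ and $N_*(g_s)\leq e^{-X^2s/4}N_*(g)$. We apply \eqref{eq.psi} and note that $\int_0^\infty e^{-X^2s/4}\mu(\mathrm ds)=2Z/X$.

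The part $s>\eta$ of $U_r$ is at most $Ze^{-\eta|z-X|^2}/|z-X|$. The center of $|g|$ is within distance $X/4$ of the origin, and $\alpha\geq1$. Treating $|z-X|\geq X/4$ and $|z-X|<X/4$ separately, we bound this contribution by
\[Ce^{-\eta X^2/16}\|g\|_{L^1}\leq Ce^{(12\eta^2-\eta/16)X^2}N(g).\]
Since $12\eta^2<\eta/16$, this proves \eqref{eq.right}.

\subsubsection{Contraction}
We now show that $\Theta\to0$. Let $T=\sqrt X$. Since $(H_\at-E_0)d=(U_r+E-E_0)\psi$, we have
\[\langle g,d\rangle=\langle S_Tg,d\rangle+\int_0^T\langle S_tg,(U_r+E-E_0)\psi\rangle\dd t.\]
Let $q(g)\leq\eta$. The components $g'$ of $S_tg$ satisfy $q(g')\leq q(g)$. By Lemma \ref{lem.atom}, \eqref{eq.E}, \eqref{eq.psi} and \eqref{eq.right}, the integral is at most $CTX^{-1}(1+\Theta)N_*(g)$.

We split the components of $S_Tg$ in two groups. If $p(g')\leq X^{-2}$, then $\|g'\|_{L^1}\leq CN(g')$ by \eqref{eq.crude}, and $|g'|$ is centered within distance $2/X$ of the origin. So \eqref{eq.d} gives $|\langle g',d\rangle|\leq o(1)N(g')$, uniformly. If $p(g')>X^{-2}$, we write
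\[|\langle g',d\rangle|\leq\Theta\,e^{X^2q(g)/2}\,X^2p(g')N(g').\]
Using both bounds of Lemma \ref{lem.atom} and taking the supremum over $g$, we obtain
\[\Theta\leq o(1)+CX^2e^{-\delta\sqrt X}\,\Theta+CX^{-1/2}(1+\Theta).\]
As $\Theta$ is finite, $\Theta\to0$.

\subsubsection{Conclusion}
Let $g$ be elementary with $\alpha\geq s_*$. If $p\leq\eta^2$, then $q=0$ and
\[|\langle g,d\rangle|\leq\Theta N(g)\leq\Theta\langle g,e^{|z|^2}\rangle.\]
If $p>\eta^2$, then $\beta/\alpha\geq\eta^2$ and $\gamma/\alpha\geq\eta^2-2/s_*\geq\eta^2/2$. Hence
\[\frac{\|g\|_{L^1}}{\langle g,e^{|z|^2}\rangle}\leq\exp\Big(X^2\Big(\frac{(\beta-\gamma)^2}{4\alpha}-\frac{\beta\gamma}{\alpha(\alpha-1)}\Big)\Big)\leq e^{-\eta^4X^2/4}.\]
In both cases $|\langle g,d\rangle|\leq\varepsilon(R)\langle g,e^{|z|^2}\rangle$, with $\varepsilon(R)\to0$.

For any elementary $g$, we apply this to $e^{-s|x|^2}g$ and integrate over $s\geq s_*$. Since $e^{y^2}\geq1$, we get the desired inequality for $g$. It extends to $\mathscr G$ because $U^>d$ and $h^\sharp$ belong to $L^2$. \qed

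\section{Estimate of the interaction term}\label{sec.5}
In view of \eqref{eq.E} and Proposition \ref{prop.w}, Theorem \ref{thm.main} is a consequence of the next statement. The assertions on $\mathfrak a$ and $\mathfrak k$ are obtained in the course of its proof.

\begin{proposition}\label{prop.final}
Let $E=E_0-Z/R+\mathscr O(R^{-2})$. Then $w_E(h,h)\sim\frac12\Lambda(R)$, and $w_E(h_1,h_2)=\mathscr O(\Lambda(R))$ for any two sources $h_1,h_2$.
\end{proposition}

\subsection{Expansion in histories}
We expand $w_E(h_1,h_2)=\int_0^\infty e^{tE}\langle h_1,e^{-tH^\flat}Ph_2\rangle\dd t$ by means of \eqref{eq.Dyson} and \eqref{eq.U}. Writing $e^{-\alpha|z|^2}=e^{-(\alpha-1)|z|^2}\Omega$, we regard a Gaussian of $h_1$ as a left vertex of strength $\alpha-1\geq1$, and a Gaussian of $Ph_2$ as a right vertex.

Each term is then described by a \emph{history}. This is a sequence of vertices $V_0,\dots,V_{n+1}$, with times $0=t_0<\dots<t_{n+1}=t$, strengths $s_i$ and heights $y_i$. The end vertices $V_0$ and $V_{n+1}$ are left and right respectively. The interior vertices have strength at most $s_*$. By Lemma \ref{lem.gauss}, and since $N(P\Omega)=\frac\pi2e^{-X^2}$, the transverse factor of a history has the form
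\[\langle\Omega,V_0e^{-t_1\LL_\perp}V_1\cdots e^{-(t-t_n)\LL_\perp}V_{n+1}P\Omega\rangle=D\,e^{-X^2J}.\]
Here $D>0$ and $J$ do not depend on $X$, and $J-1$ is the sum of the increments \eqref{eq.j}.

The other factors are $e^{tE}$, the one-dimensional heat kernels, the weights $e^{-s_iy_i^2}$ or $e^{-s_i(y_i-Y)^2}$ and $\mu(\mathrm ds_i)$ of the interior vertices, and the mixing measures of the sources. They are positive and do not depend on $X$. Thus
\begin{equation}\label{eq.hist}
w_E(h_1,h_2)=\int e^{-X^2J}\dd M,
\end{equation}
where the positive measure $M$, which includes $D$, depends on $Y$, $E$ and the sources only.

\begin{lemma}\label{lem.J}
\begin{enumerate}
\item[(i)] $D$ is nonincreasing and $J$ is nondecreasing in each strength.
\item[(ii)] With $i$ running over left vertices and $j$ over right vertices,
\[0\leq J-1\leq\tfrac12\sum_{i,j}s_is_j\,e^{-8(t_j-t_i)_+}.\]
\item[(iii)] If a right vertex precedes a left vertex, and both have strength at least $s\in(0,1]$, then $J\geq1+2s^2/9$.
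\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut the history at the vertex $V_i$. The transverse factor is a pairing \eqref{eq.pair} of two admissible Gaussians, up to positive constants. Its logarithmic derivative in $s_i$ is
\[-\frac1{\alpha+\tilde\alpha}-X^2\Big(\frac{\beta+\tilde\gamma}{\alpha+\tilde\alpha}-\epsilon\Big)\Big(\frac{\gamma+\tilde\beta}{\alpha+\tilde\alpha}-\epsilon\Big),\]
where $\epsilon=0$ for a left vertex and $\epsilon=1$ for a right vertex. Both fractions in parentheses belong to $[0,1]$, so the product is nonnegative.

(ii) Apply the operators one after the other, starting from $P\Omega$, for which $(\alpha,\beta,\gamma)=(1,2,0)$. The quantity $\alpha+1-\beta$ starts at $0$, does not increase under the flow, and changes only at left vertices, by $s_i$. The quantity $\gamma$ starts at $0$, satisfies $\dot\gamma\leq-8\gamma$, and changes only at right vertices, by $s_j$. It remains to note that $j_r\leq\frac s2(\alpha+1-\beta)$ and $j_\ell\leq\frac s2\gamma$.

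(iii) By (i) we may erase all other vertices and give strength $s$ to these two. After the left vertex has acted on $P\Omega$, we have $1-p=s/(2+s)$ and $\gamma=0$. Then $j_r\geq\frac s{2+s}\cdot\frac{2s}{2+s}$.
\end{proof}

\subsection{The orthogonal case}
Here $X=R$, $Y=0$ and $\sigma=\kappa^2/8$. A history is \emph{ordered} if all its left vertices precede all its right vertices. We denote by $w_E^{\rm o}$ the contribution of these histories. Summing the Dyson series, we find
\begin{equation}\label{eq.ord}
w_E^{\rm o}(h_1,h_2)=\langle\tilde h_1,(\LL-E)^{-1}P\tilde h_2\rangle,\qquad\tilde h_j=h_j+U^<(H_\at^\flat-E)^{-1}h_j.
\end{equation}

\subsubsection{Reduction to ordered histories}
We claim that
\begin{equation}\label{eq.sandwich}
w_E^{\rm o}\leq w_E\leq w^{\rm o}_{E+CR^{-1/4}}+Ce^{-R^2-cR}.
\end{equation}
The first inequality is clear. For the second, call a vertex \emph{strong} if its strength is at least $R^{-1/2}$. If a strong right vertex precedes a strong left one, then $J\geq1+\frac2{9R}$. Such histories contribute at most
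\[e^{-(R^2-R_0^2)(1+\frac2{9R})}\int e^{-R_0^2J}\dd M.\]
The last integral is the interaction at distance $R_0$, which is bounded by \eqref{eq.flat}.

In any other history, consider the last strong left vertex. Erase the right vertices before it and the left vertices after it. None of them is strong, and the new history is ordered. By Lemma \ref{lem.J}(i), the transverse factor has not decreased. We bound the weights $e^{-s_iy_i^2}$ of the erased vertices by $1$ and integrate out their heights. Summing over the erased vertices then costs at most
\[\exp\big(2t\,\mu([0,R^{-1/2}])\big)=e^{CR^{-1/4}t}.\]
This proves \eqref{eq.sandwich}.

\subsubsection{Moments of the mixing measure}
Let $\xi=(\alpha-1)/(\alpha+1)\in[0,1)$. To a centered mixture $k$ we attach the measure $\mathfrak n[k]=\frac\pi{\alpha+1}m_y(\mathrm d\alpha)\dd y$ and its moments
\[\mathfrak m_\theta(k)=\int\xi^{-\theta}\dd\mathfrak n[k]=\int_{\R^3}k\,\Omega\;{}_1F_1(\theta;1;2|z|^2)\dd x,\qquad\theta\geq0.\]
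The second equality follows by integrating the power series of ${}_1F_1$. Let $E$ be near $E_0$ and $\sigma_E=(4-E)/8$. Then
\begin{equation}\label{eq.moments}
\mathfrak m_\theta(\tilde h_j)<\infty\qquad\text{for }\theta<\sigma_E+\tfrac14.
\end{equation}

To see this, let $u=(\LL-E)^{-1}\tilde h_j=(H_\at^\flat-E)^{-1}h_j$. This function decays exponentially, so \eqref{eq.moments} holds for $\theta=0$. The flow multiplies the mass of $\mathfrak n$ by $e^{-4t}$, and it multiplies $\xi$ by $e^{-8t}$. Hence
\[\mathfrak m_\theta(u)=\frac{\mathfrak m_\theta(\tilde h_j)}{8(\sigma_E-\theta)}\qquad\text{for }\theta<\sigma_E.\]
A left vertex reduces the mass and replaces $\xi$ by a number at least $\max(\xi,\frac s{s+2})$. Since $s^{-1/4}$ is $\mu$-integrable near $0$, and $\xi\geq\frac13$ for a source, we get $\mathfrak m_{\theta+1/4}(\tilde h_j)\leq C+C\mathfrak m_\theta(u)$. Finitely many iterations give \eqref{eq.moments}.

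\subsubsection{Asymptotics}
Let $|E-E_0|\leq CR^{-1/4}$. By \eqref{eq.flow} and \eqref{eq.pair}, with $\omega=\xi\xi'e^{-8t}$,
\[\langle e^{-\alpha|z|^2},e^{-t\LL_\perp}Pe^{-\alpha'|z|^2}\rangle=\frac{2\pi e^{-4t}}{(\alpha+1)(\alpha'+1)(1-\omega)}\exp\Big(-R^2\,\frac{1+\omega}{1-\omega}\Big).\]
So \eqref{eq.ord} becomes $w_E^{\rm o}=\frac2\pi e^{-R^2}\iint K_R\dd\mathfrak n[\tilde h_1]\dd\mathfrak n[\tilde h_2]$, where
\[K_R=\int_0^\infty e^{-8\sigma_Et}\;\frac{e^{-(y+y')^2/4t}}{\sqrt{4\pi t}}\;\frac{e^{-2R^2\omega/(1-\omega)}}{1-\omega}\dd t.\]
For fixed $\xi,\xi'>0$ and $y,y'$, the change of variable $v=2R^2\omega$ gives
\[K_R\sim\frac{\Gamma(\sigma)}8\,\frac{(2R^2\xi\xi')^{-\sigma}}{\sqrt{\pi\ln R}}.\]

We also need a uniform bound. The last fraction in the integral is at most $e^{-R^2\omega}$. The region $t\geq\frac18\ln R$ thus contributes at most $C(R^2\xi\xi')^{-\sigma_E}(\ln R)^{-1/2}$. For $t\leq\frac18\ln R$ we use $e^{-R^2\omega}\leq C(R^2\omega)^{-\sigma_E-1/16}$, and this region contributes at most $CR^{-2\sigma_E-1/16}(\xi\xi')^{-\sigma_E-1/16}$. Altogether,
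\[K_R\leq CR^{-2\sigma}(\ln R)^{-1/2}(\xi\xi')^{-\sigma-1/8}.\]

The measures $\mathfrak n[\tilde h_j]$ increase with $E$. We enclose them between their values at $E_0\pm\epsilon$, use \eqref{eq.moments} and dominated convergence, and then let $\epsilon\to0$. With \eqref{eq.sandwich}, this gives
\[w_E(h_1,h_2)\sim\frac{\Gamma(\sigma)}{4\pi^{3/2}}\,\mathfrak m_\sigma(\tilde h_1)\,\mathfrak m_\sigma(\tilde h_2)\,(2R^2)^{-\sigma}\frac{e^{-R^2}}{\sqrt{\ln R}},\]
where $\tilde h_j$ is now taken at $E=E_0$. Since $(H^\flat_\at-E_0)^{-1}h=\phi$, we have $\tilde h=U\phi$ and $\mathfrak m_\sigma(\tilde h)=\mathfrak k\in(0,\infty)$. This proves Proposition \ref{prop.final} for $\vartheta=\frac\pi2$.

\subsection{The oblique case}
Now $\vartheta<\frac\pi2$, so $Y$ is of order $R$. The total mass of $M$ is the interaction obtained by setting $X=0$ and keeping $Y$ and $E$. We first compute this mass. Then we show that $X^2(J-1)$ is small for most histories.

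\subsubsection{The parallel problem}
It will be useful to weight the interior vertices. Given measurable functions $\rho_\ell,\rho_r$ of $(s,y)$, with values in $[0,1]$ and allowed to depend on $R$, let
\[W=\int_0^{s_*}\big(\rho_\ell e^{-s|x|^2}+\rho_re^{-s|x-Ye_3|^2}\big)\mu(\mathrm ds),\qquad G_W(E)=(-\Delta+4|z|^2-W-E)^{-1}.\]
This resolvent acts on functions radial in $z$. We write $W_1$ for the potential with $\rho_\ell=\rho_r=1$, and $\check h_2(x)=h_2(Ye_3-x)$.

Let $\Phi(y)=\kappa\min(y_+,Y)$. For some $c>0$, we have the Agmon estimates
\begin{equation}\label{eq.Agmon}
\|e^{\pm\Phi}G_W(E)e^{\mp\Phi}\|+\|e^{\pm(1+c)\Phi}G_W(E-8)e^{\mp(1+c)\Phi}\|\leq e^{C\sqrt Y}.
\end{equation}
Indeed, replace $\Phi$ by a weight $\tilde\Phi=\Phi+\mathscr O(\sqrt Y)$ with slope $\kappa-C_1Y^{-1/2}$ on $[2\sqrt Y,Y-2\sqrt Y]$ and slope $0$ elsewhere. Use the IMS formula in $y$ at the scale $\sqrt Y$. Near $y=0$ and $y=Y$ we have \eqref{eq.flat}, and elsewhere $W\leq2Z/\sqrt Y$. For $C_1$ large, this gives $G_W(E)^{-1}-|\tilde\Phi'|^2\geq Y^{-1/2}$. In the same way, $G_W(E-8)^{-1}-(1+c)^2|\tilde\Phi'|^2\geq1$ for $c$ small.

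Let $\hat\Omega=\sqrt{2/\pi}\,\Omega$, and write $[u](y)=\int\hat\Omega\,u(z,y)\dd z$.

\begin{lemma}\label{lem.parallel}
For each source $h_1$, the limit
\[A(h_1)=\lim_{y\to+\infty}y^{-\nu}e^{\kappa y}\big[(H_\at^\flat-E_0)^{-1}h_1\big](y)\]
exists, and $0<A(h_1)\leq C\|e^{2\kappa|y|}h_1\|$. Assume that $\delta(y)=(W_1-W)(0,y)$ satisfies $\|\delta\|_\infty+\int_0^Y\delta\to0$. Then
\[\langle h_1,G_W(E)\check h_2\rangle\sim2\kappa A(h_1)A(h_2)\,Y^{2\nu}e^{-\kappa Y-\nu Y/R}.\]
\end{lemma}

\begin{proof}
\emph{A scalar equation.} The function $u=G_W(E)h_1$ is a centered mixture. Let $F=[u]>0$. A vertex of strength $s$ multiplies $[e^{-\alpha|z|^2}]$ by $\frac{\alpha+1}{\alpha+1+s}\in[1-\frac s2,1]$. Hence $[Wu]=VF$, with
\[0\leq W(0,y)-V(y)\leq C\langle y\rangle^{-3}+C\langle Y-y\rangle^{-3}.\]
Fix $L$ large. On $[L,\frac34Y]$ we obtain
\[F''=\Big(\kappa^2+\frac ZR-\frac Zy-\frac Z{Y-y}+r(y)\Big)F-[h_1],\qquad\int_L^{3Y/4}|r|\leq CL^{-2}+o(1).\]
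Let
\[\zeta(y)=e^{-\kappa y-\nu y/R}\Big(\frac{yY}{Y-y}\Big)^\nu.\]
The functions $\zeta^{\pm1}$ solve the homogeneous equation up to a change of $r$ of size $\mathscr O(\epsilon)$ in $L^1$, where $\epsilon=L^{-1}+o(1)$. The usual Volterra argument \cite[Chapter 6]{Olv74} gives exact homogeneous solutions with
\[F_\pm=\zeta^{\mp1}(1+\mathscr O(\epsilon)),\qquad F_\pm'=\pm\kappa\zeta^{\mp1}(1+\mathscr O(\epsilon)).\]
The Wronskians $\mathscr W_\pm=F_\pm'F-F_\pm F'$ satisfy $\mathscr W_\pm'=F_\pm[h_1]$, and
\begin{equation}\label{eq.wronsk}
\binom F{F'}=\frac{1+\mathscr O(\epsilon)}{2\kappa}\left(\mathscr W_+\binom{F_-}{F_-'}-\mathscr W_-\binom{F_+}{F_+'}\right).
\end{equation}

\emph{The atom.} The same analysis applies on $[L,\infty)$ to $F_\at=[(H^\flat_\at-E_0)^{-1}h_1]$, with $\zeta=y^\nu e^{-\kappa y}$. Here we can normalize $F_\pm$ so that the errors tend to $0$ at infinity. Since $\mathscr W_-\to0$, we have $\mathscr W_-=\mathscr O(e^{-y^2})$. Also, $\mathscr W_+$ is nondecreasing and has a limit, which is at most $C\|e^{2\kappa|y|}h_1\|$. This limit is positive, because $F_\at/F_+$ is positive, tends to $0$, and has derivative $-\mathscr W_+/F_+^2$. Thus $A(h_1)$ exists, it has the stated bounds, and $F_\at'\sim-\kappa F_\at$.

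\emph{Matching.} Since $\|W_1-W\|_\infty\to0$, we have $u\to(H_\at^\flat-E_0)^{-1}h_1$ in $L^2$. So $F\to F_\at$ in $C^1$ near $y=L$. Moreover $\mathscr W_+(y)=\mathscr W_+(L)+\mathscr O(e^{-L^2})$. By \eqref{eq.Agmon}, $\mathscr W_-(\frac34Y)=\mathscr O(e^{-3\kappa Y/2+C\sqrt Y})$, and the same bound follows on $I=[\frac Y3,\frac{2Y}3]$. We insert this in \eqref{eq.wronsk}, let $R\to\infty$, and then let $L\to\infty$. We find that, uniformly on $I$,
\[F\sim A(h_1)\zeta,\qquad F'\sim-\kappa A(h_1)\zeta.\]

\emph{Higher transverse modes.} Let $\Pi^\perp$ be the projection orthogonal to $\hat\Omega$, and let $u_\perp=\Pi^\perp u$. Then
\[(-\partial_y^2+\LL_\perp-\Pi^\perp W-E)u_\perp=\Pi^\perp(WF\hat\Omega+h_1).\]
On radial functions orthogonal to $\hat\Omega$ we have $\LL_\perp\geq12$, and $W=\mathscr O(1/Y)$ for $y\in I$. Choose $\kappa<\kappa'<\sqrt{\kappa^2+8}$. The Agmon estimate on $I$ with the weight $e^{-\kappa'|y-Y/2|}$ and a cutoff at the ends of $I$ gives
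\[\|u_\perp\|_{H^1(|y-Y/2|\leq1)}\leq CY^{-1}\zeta(Y/2)+e^{-\kappa'Y/6-\kappa Y/3+C\sqrt Y}=o(\zeta(Y/2)).\]
The cutoff terms were bounded with \eqref{eq.Agmon}.

\emph{Conclusion.} The same results hold for $v=G_W(E)\check h_2$, with $y$ replaced by $Y-y$. Let $\chi(y)$ increase from $0$ to $1$ on $[\frac Y2,\frac Y2+1]$. Green's formula gives
\[\langle u,\check h_2\rangle+\mathscr O(e^{-cY^2})=\int\chi\,(u\check h_2-h_1v)\dd x=\int\chi'\,(u\,\partial_yv-v\,\partial_yu)\dd x.\]
Since $\zeta(y)\zeta(Y-y)=Y^{2\nu}e^{-\kappa Y-\nu Y/R}$, the lemma follows.
\end{proof}

We have $A(h)=\mathfrak a$. Since $J\geq1$, formula \eqref{eq.hist} and Lemma \ref{lem.parallel} with $W=W_1$ give
\begin{equation}\label{eq.upper}
w_E(h_1,h_2)\leq(1+o(1))\,\frac{A(h_1)A(h_2)}{\mathfrak a^2}\cdot\frac{\Lambda(R)}2.
\end{equation}
If $\vartheta=0$ this is an equality, and the proof is complete. It remains to bound $w_E(h,h)$ from below when $0<\vartheta<\frac\pi2$.

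\subsubsection{End of the proof of Proposition \ref{prop.final}}
Let $h_S$ be the part of the mixture $h$ with $\alpha\leq S$ and $|y|\leq S$. Then $w_E(h,h)\geq w_E(h_S,h_S)$. By Lemma \ref{lem.parallel}, $A(h_S)\to\mathfrak a$ as $S\to\infty$. We fix $S$, take $h_1=h_2=h_S$, and normalize $M$ into a probability measure, with expectation $\mathbb E$. By \eqref{eq.hist}, it suffices to prove that
\begin{equation}\label{eq.prob}
X^2(J-1)\to0\quad\text{in probability}.
\end{equation}

Let $K=Y^{2/3}$. A vertex is \emph{inner} if it is a left vertex with $y_i\leq K$ or a right vertex with $y_i\geq Y-K$. Otherwise it is \emph{outer}. The end vertices are inner for large $R$. We choose the weights
\[\rho_\ell(s,y)=\one_{y\leq K}+e^{-Xs}\one_{K<y<Y-2K},\qquad\rho_r(s,y)=\rho_\ell(s,Y-y).\]
The part of $\delta$ due to the left vertices is at most $CXy^{-3}\one_{y>K}+CY^{-1}\one_{y\geq Y-2K}$, and the other part is symmetric. Thus
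\[\|\delta\|_\infty+\int_0^Y\delta\leq C\Big(\frac X{K^2}+\frac KY\Big)\to0.\]
The expectation of the product of the weights of the interior vertices is
\[\frac{\langle h_S,G_W(E)\check h_S\rangle}{\langle h_S,G_{W_1}(E)\check h_S\rangle},\]
which tends to $1$ by Lemma \ref{lem.parallel}. It follows that $X\sum_{\rm outer}s_i\to0$ in probability. It also follows that, with probability tending to $1$, all left vertices have $y_i<Y-2K$ and all right vertices have $y_j>2K$.

On this last event, Lemma \ref{lem.J}(ii) and the boundedness of the strengths give
\[X^2(J-1)\leq\Big(X\sum_{\rm outer}s_i\Big)^2+CX^2(\Sigma+\Sigma'),\qquad\Sigma=\sum_{\substack{i\text{ left}\\y_i\leq K}}\ \sum_{\substack{j\text{ right}\\y_j>2K}}e^{-8(t_j-t_i)_+},\]
where $\Sigma'$ is the mirror image of $\Sigma$ and has the same law.

Let $G_1=G_{W_1}$, $V_\ell=U^<\one_{y\leq K}$ and $V_r=U^<(\cdot-Ye_3)\one_{y>2K}$. Separating the pairs with $t_j<t_i$ from those with $t_j>t_i$, we find
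\begin{align*}
\int\Sigma\dd M={}&\big\langle V_rG_1(E)h_S,\;G_1(E)V_\ell G_1(E)\check h_S\big\rangle\\
&+\big\langle h_S+V_\ell G_1(E)h_S,\;G_1(E-8)\big(\check h_S+V_rG_1(E)\check h_S\big)\big\rangle.
\end{align*}
By \eqref{eq.Agmon}, we have $\|e^\Phi G_1(E)h_S\|\leq e^{C\sqrt Y}$ and $\|e^{-\Phi}G_1(E)\check h_S\|\leq e^{-\kappa Y+C\sqrt Y}$. The same estimate shows that the operators
\[e^{-\Phi}\one_{y>2K}\,G_1(E)\,\one_{y\leq K}e^\Phi\qquad\text{and}\qquad e^{-\Phi}\one_{y\leq K}\,G_1(E-8)\,\one_{y>2K}e^\Phi\]
have norm at most $e^{-cK+C\sqrt Y}$. The mass of $M$ is at least $ce^{-\kappa Y}$, so $\mathbb E\Sigma\leq e^{-cK+C\sqrt Y}$. Since $K=Y^{2/3}$, this proves \eqref{eq.prob}.

We conclude that $\liminf 2w_E(h,h)/\Lambda(R)\geq A(h_S)^2/\mathfrak a^2$. Letting $S\to\infty$ and recalling \eqref{eq.upper}, we obtain Proposition \ref{prop.final}, and with it Theorem \ref{thm.main}. \qed

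\end{document}
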